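\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HV}{\mathcal H}
\newcommand{\LL}{\mathscr L}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Media in which all viscous HJ equations homogenize]{The stationary ergodic media in which all nonconvex\\ and possibly degenerate viscous HJ equations homogenize}
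\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stationary ergodic environments in which Hamilton-Jacobi equations homogenize without any convexity assumption. Given an ergodic action of $\R^d$, all equations with a superlinear Hamiltonian and a possibly degenerate diffusion homogenize if and only if the action has $d-1$ linearly independent periods. The positive half holds, more generally, for Isaacs equations whose coefficients are almost periodic along a hyperplane and merely stationary across it. No mixing is required. When the coefficients are periodic along the hyperplane, we also prove that correctors exist wherever the effective Hamiltonian is not locally constant in the normal direction.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper deals with the limit, as $\eps\to0^+$, of the solutions to the viscous Hamilton-Jacobi (HJ) equation
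\begin{equation}\label{eq:HJ}
\partial_tu^\eps=\eps\tr\Big(A\Big(\frac x\eps,\omega\Big)D^2u^\eps\Big)+H\Big(Du^\eps,\frac x\eps,\omega\Big)\qquad\hbox{in $(0,+\infty)\times\R^d$.}
\end{equation}
The matrix $A\ge0$ has a Lipschitz square root and may vanish. The Hamiltonian $H$ is superlinear in the momentum, and its shape is otherwise arbitrary. Both are stationary with respect to an ergodic action $(\tau_x)_{x\in\R^d}$ on a probability space. We ask for which actions all such equations homogenize, and we give a complete answer: this happens if and only if the action has $d-1$ linearly independent periods. What matters is therefore the number of directions in which the medium is disordered, whatever the dimension of the space. Precise statements are given in Section \ref{sec:results}.\smallskip

Convexity plays no role in periodic and almost periodic homogenization \cite{LPV,Ev92,Is00,LS05b}. In random media, the theory was first developed for convex Hamiltonians \cite{So99,RT00,LS05a,KRV06} and, when $A\equiv0$, for quasiconvex ones \cite{DS09,AS13}. Ziliotto \cite{Zi17} then built a planar medium in which a nonconvex first order equation does not homogenize. His construction was extended to Hamiltonians with a strict saddle point in \cite{FS17} and to viscous equations in \cite{FFZ21}. Jin \cite{Ji26} has recently shown that, in the viscous case, even quasiconvexity does not prevent this. The positive results that we know of for nonconvex random equations in dimension $d\ge2$ restrict the shape of $H$, sometimes together with the law of the medium, see \cite{ATY15,QTY18,AC18,FS17,CS17}.

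The picture is different for $d=1$. General coercive first order equations were treated in \cite{ATY16,Ga16}. Viscous equations with $H=G(p)+V(x,\omega)$ were studied under hill or hill and valley conditions on the medium. Quasiconvex $G$ were handled by Yilmaz \cite{Yi21} for positive diffusions and by Davini \cite{Da24a} for possibly degenerate ones, and general $G$ with positive diffusion in \cite{DKY24}. These conditions were later removed: see \cite{Da23,KY25} for positive diffusions, \cite{Da24b} for degenerate quasiconvex equations, and \cite{Ji26} for the general degenerate case, which is derived there from \cite{Da23,KY25} by approximation. This theory rests on the fact that the cell problem is a scalar equation for $u'$, of order at most one, whose solutions can be ordered. Nothing of the kind is available on a cylinder $\R\times\mathbb T^{d-1}$. To our knowledge, homogenization for general nonconvex $H$ was not known there, even for $d=2$ and $A\equiv0$.\smallskip

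We prove homogenization in any dimension when the coefficients are almost periodic along a hyperplane, with no assumption besides stationarity and ergodicity across it. Random cylinders and random stackings of periodic layers are typical examples. The theorem contains both the one-dimensional and the almost periodic setting. It also applies to fully nonlinear equations of Isaacs type, which the one-dimensional works above do not cover. The proof uses neither ODE arguments nor subadditivity. It is based on the remark that, in a slab, the difference between a subsolution and a supersolution at distinct levels first decreases and then increases, at a definite rate.

We then show that this is the only situation in which ergodicity suffices. Over \emph{every} ergodic action with fewer than $d-1$ independent periods there is a Hamiltonian $G(p)+V(x,\omega)$ for which \eqref{eq:HJ} does not homogenize, whatever the diffusion. In the earlier counterexamples the probability space is built for the purpose, while here it is prescribed.

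Two ideas are borrowed from earlier work. We use invariant measures on pairs formed by an environment and a solution, as Cardaliaguet and Souganidis \cite{CS17} did to construct correctors. In the negative part, the competition between thin regions of high and low potential near a saddle point is the mechanism of \cite{Zi17,FS17}.\smallskip

Section \ref{sec:setting} contains the assumptions, the statements and a plan of the proof. The deterministic estimates are in Section \ref{sec:PDE}, and the ergodic-theoretic tool is in Section \ref{sec:slopes}. Homogenization is proved in Section \ref{sec:hom}, and correctors are discussed in Section \ref{sec:correctors}. The counterexamples are built in Section \ref{sec:nonhom}.

\section{Setting the stage}\label{sec:setting}

\subsection{Assumptions and main results}\label{sec:results}

Let $\Omega$ be a Polish space, $\P$ a Borel probability measure on it, and $\F$ the completed Borel $\sigma$-algebra. Let $\tau=(\tau_x)_{x\in\R^d}$ be a jointly Borel, measure preserving and ergodic action of $\R^d$ on $\Omega$. A measurable field $f$ is \emph{stationary} if $f(x,\omega)=f(0,\tau_x\omega)$ for all $x$ and $\omega$.

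We consider the equation
\begin{equation}\label{eq:main}
\partial_tu^\eps=F\Big(\eps D^2u^\eps,Du^\eps,\frac x\eps,\omega\Big)\qquad\hbox{in $(0,+\infty)\times\R^d$,}
\end{equation}
where, for some finite sets $I$ and $J$,
\[
F(M,p,x,\omega)=\min_{i\in I}\max_{j\in J}\big\{\tr(A_{ij}(x,\omega)M)+H_{ij}(p,x,\omega)\big\}.
\]
Equation \eqref{eq:HJ} is the case where $I$ and $J$ are singletons. We call $F$ \emph{admissible} if its coefficients are stationary and there are constants $\kappa,\alpha_0,\alpha_1>0$ and $\gamma>1$ such that each pair $(A,H)=(A_{ij},H_{ij})$ satisfies, for every $\omega$:
\begin{itemize}
\item[(A)] $A=\sigma\sigma^T$, where $\sigma$ is a stationary field of $d\times d$ matrices, $|\sigma|\le\kappa$, and $\sigma$ is $\kappa$-Lipschitz in $x$;\smallskip
\item[(H1)] $\alpha_0|p|^\gamma-1/\alpha_0\le H(p,x,\omega)\le\alpha_1(|p|^\gamma+1)$;\smallskip
\item[(H2)] $|H(p,x,\omega)-H(q,x,\omega)|\le\alpha_1(|p|+|q|+1)^{\gamma-1}|p-q|$;\smallskip
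\item[(H3)] $|H(p,x,\omega)-H(p,x',\omega)|\le\alpha_1(|p|^\gamma+1)|x-x'|$.
\end{itemize}
Matrices carry the Frobenius norm, and equations are meant in the viscosity sense \cite{CIL92}.

We say that \eqref{eq:main} \emph{homogenizes} if there are a continuous function $\HV:\R^d\to\R$ and an event of probability 1 on which the following holds. For every uniformly continuous $g$, the solutions $u^\eps$ with initial datum $g$ converge, locally uniformly on $[0,+\infty)\times\R^d$, to the solution of
\begin{equation}\label{eq:effective}
\partial_t\overline u=\HV(D\overline u)\quad\hbox{in $(0,+\infty)\times\R^d$},\qquad\overline u(0,\cdot)=g.
\end{equation}

\begin{definition}
The \emph{period group} of the action is
\[
\Per(\tau):=\{x\in\R^d:\ \tau_x\omega=\omega\ \hbox{for $\P$-a.e. $\omega$}\}.
\]
The \emph{rank} of the action is $d-\dim\spn\Per(\tau)$.
\end{definition}

Here is the main result of the paper.

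\begin{theorem}\label{thm:main}
Let $d\ge1$ and fix a diffusion matrix $A$ satisfying (A), for instance $A\equiv0$ or the identity. The following are equivalent:
\begin{itemize}
\item[(i)] the action $\tau$ has rank at most 1;
\item[(ii)] equation \eqref{eq:main} homogenizes for every admissible $F$;
\item[(iii)] equation \eqref{eq:HJ} homogenizes for every stationary $H=G(p)+V(x,\omega)$ satisfying (H1)--(H3).
\end{itemize}
\end{theorem}

We deduce it from two more precise statements. For the first, we say that $z\in\R^d$ is a \emph{$(\vartheta,R)$-almost period} of the environment $\omega$ if
\[
|\sigma_{ij}(x+z,\omega)-\sigma_{ij}(x,\omega)|+|H_{ij}(q,x+z,\omega)-H_{ij}(q,x,\omega)|\le\vartheta
\]
for all $x\in\R^d$, $|q|\le R$ and all $i,j$. Given a linear hyperplane $E\subset\R^d$, consider the condition
\begin{itemize}
\item[(AP)] almost surely, for all $\vartheta,R>0$ there is $L>0$ such that every ball of radius $L$ in $E$ contains a $(\vartheta,R)$-almost period.
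\end{itemize}
For $d=1$ we have $E=\{0\}$, and (AP) always holds.

\begin{theorem}\label{thm:hom}
If $F$ is admissible and satisfies (AP) for some hyperplane $E$, then \eqref{eq:main} homogenizes. The effective Hamiltonian $\HV$ is locally Lipschitz and satisfies the bounds in (H1).
\end{theorem}

\begin{theorem}\label{thm:nonhom}
Suppose that $\tau$ has rank at least 2, and let $e_1,e_2$ be orthonormal vectors orthogonal to $\Per(\tau)$. Let $G$ satisfy (H1)--(H2) and, for some $a>0$,
\[
G(se_1)>G(0)=0>G(se_2)\qquad\hbox{for $0<|s|\le a$.}
\]
For every small $\beta>0$ there are a stationary $2\beta$-Lipschitz potential $V$ with $|V|\le\beta$ and a deterministic sequence $\eps_n\to0$ with the following property. For every $A$ satisfying (A), the solution of \eqref{eq:HJ} with $H=G+V$ and zero initial datum satisfies
\[
\lim_{n\to+\infty}(-1)^{n+1}u^{\eps_n}(1,0,\omega)=\beta\qquad\hbox{almost surely.}
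\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (i) holds, $\Per(\tau)$ contains a lattice of some hyperplane $E$. Stationary fields are almost surely periodic with respect to this lattice, so (ii) follows from Theorem \ref{thm:hom}. Clearly (ii) implies (iii). If (i) fails, Theorem \ref{thm:nonhom} with $G(p)=(p\cdot e_1)^2-(p\cdot e_2)^2+|p|^4$ shows that (iii) fails.
\end{proof}

Our last result is about the cell problem
\begin{equation}\label{eq:cell}
F(D^2w,p+Dw,x,\omega)=\HV(p)\qquad\hbox{in $\R^d$.}
\end{equation}
Suppose that the coefficients are almost surely periodic with respect to a lattice $\Gamma$ of the hyperplane $E$, and let $e$ be a unit normal to $E$. A \emph{corrector} is a $\Gamma$-periodic Lipschitz solution of \eqref{eq:cell} with $w(0)=0$ and $w(x)=o(|x|)$ as $|x|\to+\infty$.

\begin{theorem}\label{thm:correctors}
In this setting, let $p\in\R^d$ be such that $t\mapsto\HV(p+te)$ is not constant on any neighborhood of $0$. Then a corrector exists almost surely.

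Assume in addition that the equation is \eqref{eq:HJ}, with $A$ positive definite at every point. Then there is a unique, up to null sets, measurable choice of correctors with stationary increments, that is, such that $w(\cdot+\xi,\omega)-w(\xi,\omega)=w(\cdot,\tau_\xi\omega)$ almost surely for each $\xi\in\R^d$.
\end{theorem}

For $d=1$, the alternative between correctors and flat pieces is a central feature of \cite{Da23,KY25}. Inside a flat piece correctors may fail to exist, see \cite{LS03}.

\begin{remark}
If all the $A_{ij}$ vanish, Theorem \ref{thm:hom} holds for Hamiltonians that are uniformly coercive, and bounded and Lipschitz for $p$ in bounded sets, uniformly in $\omega$. Indeed, Lipschitz data then give solutions with $|Du^\eps|\le R$ for some $R$ independent of $\eps$. One can thus replace $H$ by $H(\pi_Rp,x,\omega)+|p-\pi_Rp|^2$, where $\pi_R$ is the projection on the closed ball of radius $R$.
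\end{remark}

\begin{remark}
Theorem \ref{thm:nonhom} applies to every free ergodic action when $d\ge2$. It applies in particular to free linear flows on tori, for which coefficients that are continuous on the torus do homogenize. Hence the uniformity in $x$ required in (AP) cannot be replaced by almost periodicity in the mean.
\end{remark}

\subsection{Plan of the proof and a reduction}\label{sec:plan}

Fix $p\in\R^d$, and write $F_p[u]:=F(D^2u,p+Du,x,\omega)$. To prove Theorem \ref{thm:hom} we show that $\delta v_\delta(0,\omega)$ converges as $\delta\to0^+$, where $v_\delta=v^p_\delta$ is the bounded solution of
\begin{equation}\label{eq:discounted}
\delta v_\delta=F_p[v_\delta]\qquad\hbox{in $\R^d$.}
\end{equation}
If it does not, pick two levels $\mu<\lambda$ strictly between its lower and upper limits. From $v_\delta$ we obtain subsolutions at level $\lambda$ along one sequence of scales, and supersolutions at level $\mu$ along another. They are defined on wide slabs parallel to $E$. Averaging over translations turns them into entire sub- and supersolutions that have an asymptotic slope in the normal direction. We control only the mean of this slope, which is at most a small positive number.

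The main step is the following. Suppose that an entire supersolution has a slope $s$ below a small positive threshold. By Lemma \ref{lem:V}, the subsolutions on slabs must grow faster than this supersolution, by a fixed amount $c>0$, throughout half of the slab. Averaging gives an entire subsolution whose slope is at least $s+c$ and is still below the threshold. The same holds with the roles exchanged. Iterating, we exceed the threshold, which is a contradiction.\smallskip

In Sections \ref{sec:slopes}--\ref{sec:correctors} we identify $\omega$ with its family of coefficients $(\sigma_{ij},H_{ij})$. The families satisfying (A) and (H1)--(H3) with given constants form a compact metrizable space for local uniform convergence. Translations act continuously on this space, and the law of the coefficients is invariant and ergodic. We can therefore assume there that $\Omega$ is this compact space.

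\section{Deterministic equations in a slab}\label{sec:PDE}

In this section $\omega$ is fixed and omitted. We set $\langle x\rangle:=(1+|x|^2)^{1/2}$. The inequality $F_p[u]\ge\lambda$ is tested with smooth functions touching $u$ from above, and we then call $u$ a \emph{subsolution at level $\lambda$}. The inequality $F_p[u]\le\lambda$ is tested from below and defines \emph{supersolutions}.

The operator $F$ is nondecreasing in $M$, and
\begin{equation}\label{eq:lip}
|F(M,q,x)-F(M',q',x)|\le C_R\big(|M-M'|+|q-q'|\big)\qquad\hbox{for $|q|,|q'|\le R$.}
\end{equation}
We also recall that, for all $d\times d$ matrices $\sigma,\sigma'$,
\begin{equation}\label{eq:matrix}
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3\alpha\begin{pmatrix}\mathrm{Id}&-\mathrm{Id}\\-\mathrm{Id}&\mathrm{Id}\end{pmatrix}
\quad\Longrightarrow\quad
\tr(\sigma\sigma^TX)-\tr(\sigma'\sigma'^TY)\le3\alpha|\sigma-\sigma'|^2.
\end{equation}
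To bound the difference of two min-max expressions from above, it is enough to do so for each pair $(i,j)$. The doubling of variables of \cite{CIL92} therefore gives the usual comparison principles for \eqref{eq:main} and \eqref{eq:discounted} whenever one of the two functions is Lipschitz in $x$. It also gives the following local form:
\begin{itemize}
\item[(CP)] if $u,w$ are Lipschitz and $F_p[u]\ge\lambda>\mu\ge F_p[w]$ in an open set, then $u-w$ has no local maximum in that set.
\end{itemize}

The next estimate is well known for \eqref{eq:HJ}, see \cite{CLP10,AT15}. We recall the argument of those papers to check that it applies to $F$.

\begin{prop}\label{prop:wellposed}
For $\delta>0$, equation \eqref{eq:discounted} has a unique bounded Lipschitz solution. It satisfies
\[
\inf_xF(0,p,x)\le\delta v^p_\delta\le\sup_xF(0,p,x),\qquad\|Dv^p_\delta\|_\infty\le K,\qquad\delta\|v^p_\delta-v^q_\delta\|_\infty\le C|p-q|,
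\]
where $K$ and $C$ depend only on $d$, on the constants in (A) and (H1)--(H3), and on a bound for $|p|$ and $|q|$. If $Dg$ and $D^2g$ are bounded, then \eqref{eq:main} has a unique Lipschitz solution with initial datum $g$, and its Lipschitz constant is bounded uniformly in $\eps\in(0,1]$.
\end{prop}

\begin{proof}
After a translation in the momentum variable, which only changes the constants, we can take $p=0$. Replace $F(M,q,x)$ by $F(M,\pi_Rq,x)$. Perron's method gives a bounded, uniformly continuous solution $v$ of the truncated equation satisfying the first bound. In particular $|\delta v|\le\Lambda$, with $\Lambda$ independent of $\delta$ and $R$.

Let $R>K+1$ and suppose that $v(x)-v(x')-K|x-x'|$ is positive somewhere. Maximize this function after subtracting $\vartheta(\langle x\rangle+\langle x'\rangle)$. As $\vartheta\to0^+$, the distance $r:=|x-x'|$ at the maximum point stays in a compact subset of $(0,+\infty)$. Set $q:=K(x-x')/r$. The theorem of sums \cite[Theorem 3.2]{CIL92} gives $X,Y$ as in \eqref{eq:matrix}, with $\alpha=K/r$, such that
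\[
F(Y,q,x')-o(1)\le\delta v(x')\le\delta v(x)\le F(X,q,x)+o(1).
\]
Let $b:=2\alpha_1/\alpha_0$. Apply \eqref{eq:matrix} to $\sigma_{ij}(x)$ and $\sqrt{1+br}\,\sigma_{ij}(x')$, which differ by at most $\kappa(1+b)r$. With (H1) and (H3) we get
\begin{align*}
-br\Lambda-o(1)&\le F(X,q,x)-(1+br)F(Y,q,x')\\
&\le3\kappa^2(1+b)^2Kr+\alpha_1(K^\gamma+1)r-br(\alpha_0K^\gamma-1/\alpha_0).
\end{align*}
Dividing by $r$ gives $K^\gamma\le C(1+K)$, which is false for large $K$. For such a $K$ the function $v$ is $K$-Lipschitz, and so it solves the original equation. Uniqueness and the dependence on $p$ follow from comparison and \eqref{eq:lip}.

For the evolution equation, rescale to $\eps=1$ and truncate in the same way. The first and second derivatives of the rescaled datum are bounded uniformly in $\eps\le1$, so comparison gives $|\partial_tu|\le\Lambda$. We then repeat the computation with $K>\|Dg\|_\infty$, using the parabolic theorem of sums, with the time derivatives in place of $\delta v(x)$ and $\delta v(x')$.
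\end{proof}

By comparison, the solution of \eqref{eq:main} depends on $g$ in a nonexpansive way for the uniform norm. Uniform approximation then yields the unique uniformly continuous solution for every uniformly continuous $g$.\smallskip

From now on $e$ is a unit normal to $E$. The \emph{slab over} an interval is the set of $x$ such that $x\cdot e$ belongs to the interior of that interval. We let $\LL(K,B)$ be the set of $K$-Lipschitz functions $u$ on $\R^d$ with
\[
|u(x+z)-u(x)|\le B\qquad\hbox{for all $x\in\R^d$ and $z\in E$.}
\]
The \emph{profile} of $u$ is the function $\hat u(y):=u(ye)$, $y\in\R$.

\begin{lemma}\label{lem:V}
Given $p$, $K$ and $\Delta>0$, there is $c>0$, independent of $B$ and of the environment, such that the following holds with $C:=2B+c$. Let $N>4C/c$, and let $u,w\in\LL(K,B)$ satisfy
\[
F_p[u]\ge\mu+\Delta\quad\hbox{and}\quad F_p[w]\le\mu\qquad\hbox{in the slab over $[y_0-N,y_0+N]$.}
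\]
Set $\psi:=\hat u-\hat w$.
\begin{itemize}
\item[(i)] If $\psi(y_0-N)\le\psi(y_0)+cN/2$, then
\[
\psi(y')-\psi(y)\ge c(y'-y)-C\qquad\hbox{for $y_0\le y\le y'\le y_0+N$.}
\]
\item[(ii)] If $\psi(y_0+N)\le\psi(y_0)+cN/2$, then
\[
\psi(y)-\psi(y')\ge c(y'-y)-C\qquad\hbox{for $y_0-N\le y\le y'\le y_0$.}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $y_1\le y\le y_2$ in $[y_0-N,y_0+N]$ and let $\varphi(x):=c\langle x-ye\rangle$. By \eqref{eq:lip} we can fix $c\in(0,1]$, depending only on $p,K,\Delta$ and the structural constants, so that $F_p[w+\varphi]\le\mu+\Delta/2$ in the slab. The function $u-w$ is bounded on $\{y_1\le x\cdot e\le y_2\}$, so $u-w-\varphi$ attains its maximum on this set. By (CP) it does so on the boundary. Comparing with the value at $ye$, we find
\begin{equation}\label{eq:threepoints}
\psi(y)\le\max\big\{\psi(y_1)-c(y-y_1),\ \psi(y_2)-c(y_2-y)\big\}+C.
\end{equation}

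To prove (i), take $y_1:=y_0-N$. Whenever the middle point is at least $y_0$, the first entry of the maximum is at most $\psi(y_0)-cN/2<\psi(y_0)-2C$. Let $y_0\le y\le y'$. For the triple $y_1,y_0,y$, inequality \eqref{eq:threepoints} must hold with the second entry, hence $\psi(y)\ge\psi(y_0)-C$. This in turn rules out the first entry for the triple $y_1,y,y'$, and the second entry gives the assertion. Item (ii) is symmetric.
\end{proof}

If the coefficients are periodic along $E$, then so is $v_\delta$, which therefore belongs to some $\LL(K,B)$ with $B$ independent of $\delta$. Under (AP) we use the following substitute. The sup-convolution estimate in its proof is of the kind used for continuous dependence results, see \cite{JK02}.

\begin{lemma}\label{lem:flatten}
Suppose that the environment has the property in (AP). Fix $p$, and let $K$ be as in Proposition \ref{prop:wellposed}. For every $\rho>0$ there is $B$ such that, for every $\delta>0$, there are $u^+_\delta,u^-_\delta\in\LL(K,B)$ with
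\[
F_p[u^+_\delta]\ge\delta u^+_\delta-\rho,\qquad F_p[u^-_\delta]\le\delta u^-_\delta+\rho,\qquad
v_\delta-\frac\rho\delta\le u^-_\delta\le v_\delta\le u^+_\delta\le v_\delta+\frac\rho\delta\qquad\hbox{in $\R^d$.}
\]
\end{lemma}

\begin{proof}
Let $\alpha,\vartheta>0$, and let $P$ be the set of $(\vartheta,|p|+K)$-almost periods in $E$. For $z\in P$ define the $K$-Lipschitz function
\[
u^z(x):=\max_{\xi\in\R^d}\Big\{v_\delta(\xi+z)-\frac\alpha2|x-\xi|^2\Big\}.
\]
Let a smooth $\varphi$ touch $u^z$ from above at $x$, and let $\xi$ be a corresponding maximizer. Then $q:=\alpha(\xi-x)=D\varphi(x)$ and $|q|\le K$. We apply the theorem of sums to $v_\delta(\xi+z)-\varphi(x)-\frac\alpha2|x-\xi|^2$. It gives $X,Y$ as in \eqref{eq:matrix}, with $Y\le D^2\varphi(x)$, such that
\begin{align*}
\delta u^z(x)\le\delta v_\delta(\xi+z)&\le F(X,p+q,\xi+z)\\
&\le F(D^2\varphi(x),p+q,x)+3\alpha\Big(\vartheta+\frac{\kappa K}\alpha\Big)^2+\vartheta+\frac{C}\alpha.
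\end{align*}
Choose first $\alpha$ large and then $\vartheta$ small, so that the last three terms add up to at most $\rho$. These choices do not depend on $\delta$.

The function $u^+_\delta:=\sup_{z\in P}u^z$ is bounded and $K$-Lipschitz. As a supremum of subsolutions, it satisfies the required differential inequality. We have $u^+_\delta\ge v_\delta$ because $0\in P$, and $u^+_\delta\le v_\delta+\rho/\delta$ by comparison. Finally, with $L$ as in (AP),
\[
-KL\le u^+_\delta(x)-\sup_{z\in E}v_\delta(x+z)\le\frac{K^2}{2\alpha}.
\]
The supremum here depends only on $x\cdot e$, so we can take $B:=KL+K^2/(2\alpha)$. The function $u^-_\delta$ is defined in the same way with infima.
\end{proof}

\section{About slopes}\label{sec:slopes}

We need a notion of slope that excludes zigzags on intermediate scales.

\begin{definition}
A Lipschitz function $f:\R\to\R$ \emph{has slope $s$} if
\[
\lim_{\ell\to+\infty}\ \limsup_{N\to+\infty}\ \frac1N\int_{-N}^N\Big|\frac{f(y+\ell)-f(y)}\ell-s\Big|\,dy=0.
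\]
A function in $\LL(K,B)$ has slope $s$ if its profile does.
\end{definition}

The integral of $(f(y+\ell)-f(y))/\ell$ over $[0,N]$ equals $f(N)-f(0)+O(\ell)$, and similarly over $[-N,0]$. Hence a function with slope $s$ satisfies $f(y)/y\to s$ as $|y|\to+\infty$. Translating a function of $\LL(K,B)$ does not change its slope.

We shall use the ergodic theorem in the following form. If $\phi$ is bounded and measurable on $\Omega$, then, almost surely,
\begin{equation}\label{eq:ergodic}
x\mapsto\phi(\tau_{Nx}\omega)\quad\hbox{converges to $\E[\phi]$ weakly in $L^2_{\rm loc}(\R^d)$ as $N\to+\infty$.}
\end{equation}
We call $\omega$ \emph{generic} if \eqref{eq:ergodic} holds for every continuous $\phi$. Since $\Omega$ is compact and metrizable, almost every $\omega$ is generic.

The space $\mathscr X:=\Omega\times\{w\in\LL(K,B):w(0)=0\}$ is compact for local uniform convergence. The group $\R^d$ acts continuously on it by
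\[
T_x(\omega,w):=\big(\tau_x\omega,\ w(x+\cdot)-w(x)\big).
\]

\begin{prop}\label{prop:average}
Let $\omega$ be generic, $N_n\to+\infty$ and $u_n\in\LL(K,B)$. Let $I_n$ be either $[0,N_n]$ for all $n$, or $[-N_n,0]$ for all $n$. Denote by $\theta_n$ the increment of $\hat u_n$ over $I_n$ divided by $N_n$, and by $\nu_n$ the law of
\[
\big(\tau_x\omega,\ u_n(x+\cdot)-u_n(x)\big)
\]
when $x$ is uniformly distributed on the cube $I_n\times[0,N_n]^{d-1}\subset\R e\times E$. Along a subsequence, $\theta_n\to\theta$ and $\nu_n$ converges weakly to a $T$-invariant probability measure $\nu$ on $\mathscr X$ with first marginal $\P$. Moreover:
\begin{itemize}
\item[(i)] For $\nu$-a.e. $(\omega',w)$ the function $w$ has a slope $S$, and $\int S\,d\nu=\theta$.
\item[(ii)] Suppose that $F_p[u_n]\ge\lambda-o(1)$ in the slab over $I_n$, in the environment $\omega$. Then $\nu$-a.e. $(\omega',w)$ satisfies $F_p[w]\ge\lambda$ in $\R^d$, in the environment $\omega'$. The same holds for supersolutions.
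\item[(iii)] Suppose that $f$ has slope $s$ and that, for some constants $c,C$ and all large $n$,
\begin{equation}\label{eq:faster}
\hat u_n(y')-\hat u_n(y)\ge f(y')-f(y)+c(y'-y)-C\qquad\hbox{for all $y\le y'$ in $I_n$.}
\end{equation}
Then $S\ge s+c$, $\nu$-almost surely.
\end{itemize}
\end{prop}

\begin{proof}
A convergent subsequence exists by compactness. The limit is invariant because a fixed translation changes a vanishing fraction of the cube. Its first marginal is $\P$ because $\omega$ is generic.

(i) Under $\nu$, the profile $\hat w$ is Lipschitz and has stationary increments. By Birkhoff's theorem, $S:=\lim_{\ell\to+\infty}\hat w(\ell)/\ell$ exists almost surely, is invariant, and has the same mean as $\hat w(1)$. Integrating $u_n(x+e)-u_n(x)$ along the lines parallel to $e$, we get
\[
\int\hat w(1)\,d\nu_n=\theta_n+O\big((K+B)/N_n\big).
\]
Hence $\int S\,d\nu=\theta$. The bounded functions $\phi_k:=\sup_{\ell\ge k}|\hat w(\ell)/\ell-S|$ decrease to $0$ almost surely, and so do their conditional expectations $\overline\phi_k$ given the $\sigma$-algebra of $(T_{ye})_{y\in\R}$-invariant sets. By Birkhoff's theorem again, almost surely, for all $k\in\N$ and $\ell\ge k$,
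\[
\limsup_{N\to+\infty}\frac1N\int_{-N}^N\Big|\frac{\hat w(y+\ell)-\hat w(y)}\ell-S\Big|\,dy
\le\lim_{N\to+\infty}\frac1N\int_{-N}^N\phi_k\circ T_{ye}\,dy=2\overline\phi_k.
\]
Thus $w$ has slope $S$.

(ii) For $k\in\N$, consider the set of pairs $(\omega',w)$ such that $F_p[w]\ge\lambda-1/k$ in the ball $B_k$. It is closed by the stability of viscosity subsolutions, and its $\nu_n$-measure tends to 1. It therefore has $\nu$-measure 1.

(iii) If $y=x\cdot e$, then $u_n(x+\ell e)-u_n(x)$ differs from $\hat u_n(y+\ell)-\hat u_n(y)$ by at most $2B$. Also, $y+\ell\in I_n$ for all but a vanishing fraction of the points $y\in I_n$. So \eqref{eq:faster} gives
\[
\int\Big(s+c-\frac{\hat w(\ell)}\ell\Big)^+d\nu\le\frac{|C|+2B}\ell+\limsup_{N\to+\infty}\frac1N\int_{-N}^N\Big|\frac{f(y+\ell)-f(y)}\ell-s\Big|\,dy.
\]
Letting $\ell\to+\infty$, we obtain $\int(s+c-S)^+d\nu=0$.
\end{proof}

\section{The homogenization result}\label{sec:hom}

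In this section $F$ is admissible and satisfies (AP). Fix $p\in\R^d$, and let $K>0$ be as in Proposition \ref{prop:wellposed}. By uniqueness and stability, $v_\delta$ is stationary and $v_\delta(0,\omega)$ is continuous in $(\delta,\omega)$. The quantities
\[
\HV^L(p):=\liminf_{\delta\to0^+}\delta v_\delta(0,\omega),\qquad\HV^U(p):=\limsup_{\delta\to0^+}\delta v_\delta(0,\omega)
\]
are translation invariant because of the Lipschitz bound. They are therefore almost surely constant. The next lemma is a standard consequence of the ergodic theorem, cf. \cite{AS12}.

\begin{lemma}\label{lem:egorov}
Almost surely, for every $R>0$,
\[
\HV^L(p)\le\liminf_{\delta\to0^+}\ \inf_{|x|\le R/\delta}\delta v_\delta(x,\omega),\qquad
\limsup_{\delta\to0^+}\ \sup_{|x|\le R/\delta}\delta v_\delta(x,\omega)\le\HV^U(p).
\]
\end{lemma}

\begin{proof}
For each $k\in\N$, choose $\delta_k>0$ so that the event
\[
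\Omega_k:=\big\{\HV^L(p)-1/k\le\delta v_\delta(0,\cdot)\le\HV^U(p)+1/k\ \hbox{ for all $\delta\le\delta_k$}\big\}
\]
has positive probability. Let $\omega$ satisfy \eqref{eq:ergodic} for the indicator functions of all these events. Cover $\overline B_R$ by finitely many balls of radius $1/k$. For small $\delta$, each of them contains a point $x$ with $\tau_{x/\delta}\omega\in\Omega_k$. Since $x\mapsto\delta v_\delta(x/\delta,\omega)$ is $K$-Lipschitz, both inequalities hold up to an error $(2K+1)/k$. We conclude by letting $k\to+\infty$.
\end{proof}

We now come to the main step.

\begin{prop}\label{prop:key}
We have $\HV^L(p)=\HV^U(p)$.
\end{prop}

\begin{proof}
Suppose that $\Delta:=(\HV^U(p)-\HV^L(p))/3$ is positive. Set
\[
\lambda:=\HV^U(p)-\Delta,\qquad\mu:=\HV^L(p)+\Delta,
\]
so that $\lambda=\mu+\Delta$. Let $c$ be given by Lemma \ref{lem:V}, and set
\[
r:=\frac\Delta{4K},\qquad\rho:=\min\Big\{\frac\Delta4,\frac{cr}8\Big\}.
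\]
Let $\Omega_0$ be a set of probability 1 whose elements are generic, have the property in (AP), give the almost sure values of $\HV^L(p)$ and $\HV^U(p)$, and satisfy Lemma \ref{lem:egorov}.

Denote by $\Sigma^+$ the set of numbers $s\le c/4$ for which there are $\omega\in\Omega_0$, $B<+\infty$ and $w\in\LL(K,B)$ such that $w$ has slope $s$ and $F_p[w]\ge\lambda$ in $\R^d$, in the environment $\omega$. Define $\Sigma^-$ in the same way, with the inequality $F_p[w]\le\mu$. We shall prove that both sets are nonempty and that
\begin{equation}\label{eq:ladder}
\sup\Sigma^+\ge\sup\Sigma^-+c,\qquad\sup\Sigma^-\ge\sup\Sigma^++c.
\end{equation}
Since both sets are bounded above, this is a contradiction.\smallskip

\noindent\emph{Step 1: subsolutions on slabs.} Let $\omega\in\Omega_0$, and choose $\delta_n\to0^+$ with $\delta_nv_{\delta_n}(0,\omega)\to\HV^U(p)$. Let $u_n:=u^+_{\delta_n}\in\LL(K,B)$ be given by Lemma \ref{lem:flatten}, and let $N_n:=r/\delta_n$. In the slab over $[-N_n,N_n]$ we have, for large $n$,
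\[
F_p[u_n]\ge\delta_nu_n(0)-Kr-\delta_nB-\rho\ge\HV^U(p)-\frac\Delta2-o(1)\ge\lambda.
\]
By Lemma \ref{lem:egorov}, $\delta_n\hat u_n(\pm N_n)\le\HV^U(p)+\rho+o(1)$, while $\delta_n\hat u_n(0)\ge\HV^U(p)-o(1)$. Since $\rho/r\le c/8$, it follows that
\begin{equation}\label{eq:peak}
\hat u_n(\pm N_n)-\hat u_n(0)\le\big(c/8+o(1)\big)N_n.
\end{equation}
Apply Proposition \ref{prop:average} with $I_n=[0,N_n]$. For $\nu$-a.e. pair, the environment belongs to $\Omega_0$ and the function is an entire subsolution at level $\lambda$ with a slope $S$. By \eqref{eq:peak} the mean of $S$ is at most $c/8$, so $S\le c/4$ with positive probability. Hence $\Sigma^+$ is nonempty.\smallskip

\noindent\emph{Step 2: the gain in slope.} Let $s\in\Sigma^-$, with associated environment $\omega$ and supersolution $w$. Carry out Step 1 in this same environment, and increase $B$ so that $w\in\LL(K,B)$. This does not affect $c$. Set $\psi_n:=\hat u_n-\hat w$. From \eqref{eq:peak} and $s\le c/4$ we get, for large $n$,
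\[
\psi_n(-N_n)-\psi_n(0)\le\big(c/8+s+o(1)\big)N_n\le cN_n/2.
\]
By Lemma \ref{lem:V}(i), inequality \eqref{eq:faster} holds on $[0,N_n]$ with $f=\hat w$. Proposition \ref{prop:average}(iii) gives $S\ge s+c$ almost surely. We still have $S\le c/4$ with positive probability, so $\Sigma^+$ contains a number which is at least $s+c$.\smallskip

\noindent\emph{Step 3: exchanging the roles.} For $\omega\in\Omega_0$, choose instead $\delta_n\to0^+$ with $\delta_nv_{\delta_n}(0,\omega)\to\HV^L(p)$. Set $u_n:=u^-_{\delta_n}$ and $N_n:=r/\delta_n$. As in Step 1, $F_p[u_n]\le\mu$ in the slab over $[-N_n,N_n]$ for large $n$, and
\[
\hat u_n(0)-\hat u_n(\pm N_n)\le\big(c/8+o(1)\big)N_n.
\]
This time we apply Proposition \ref{prop:average} with $I_n=[-N_n,0]$. The mean of $S$ is again at most $c/8$, so $\Sigma^-$ is nonempty.

Let now $s\in\Sigma^+$, with associated environment $\omega$ and subsolution $w$, and make this construction in that environment. For $\psi_n:=\hat w-\hat u_n$ and large $n$,
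\[
\psi_n(N_n)-\psi_n(0)\le\big(s+c/8+o(1)\big)N_n\le cN_n/2.
\]
By Lemma \ref{lem:V}(ii), inequality \eqref{eq:faster} holds on $[-N_n,0]$ with $f=\hat w$. Thus $\Sigma^-$ contains a number which is at least $s+c$. Together with Step 2, this proves \eqref{eq:ladder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Let $\HV(p)$ be the common value in Proposition \ref{prop:key}. By Proposition \ref{prop:wellposed}, $\HV$ is locally Lipschitz and satisfies the bounds in (H1). Apply Lemma \ref{lem:egorov} to all rational $p$, and use the Lipschitz dependence of $\delta v^p_\delta$ on $p$. We obtain a set $\hat\Omega$ of probability 1 on which
\begin{equation}\label{eq:convergence}
\lim_{\delta\to0^+}\ \sup_{|x|\le R/\delta}|\delta v^p_\delta(x,\omega)-\HV(p)|=0\qquad\hbox{for all $p\in\R^d$ and $R>0$.}
\end{equation}

We conclude by the perturbed test function method \cite{Ev92}. Fix $\omega\in\hat\Omega$. By uniform approximation we can assume that $Dg$ and $D^2g$ are bounded. The functions $u^\eps$ are then equi-Lipschitz. Let $u$ be a locally uniform limit along some sequence $\eps\to0^+$.

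Suppose that $u-\varphi$ has a strict local maximum at $(t_0,x_0)$, with $\varphi$ smooth and $t_0>0$, and that $\partial_t\varphi(t_0,x_0)>\HV(p)$ for $p:=D\varphi(t_0,x_0)$. By \eqref{eq:lip} and \eqref{eq:convergence}, the function
\[
\varphi^\eps(t,x):=\varphi(t,x)+\eps v^p_\eps(x/\eps,\omega)
\]
is a Lipschitz supersolution of \eqref{eq:main} in a fixed small cylinder around $(t_0,x_0)$, for small $\eps$. It converges there uniformly to $\varphi+\HV(p)$. By comparison, $u^\eps-\varphi^\eps$ attains its maximum over the cylinder on the boundary. In the limit, this contradicts the strict maximum at $(t_0,x_0)$.

Hence $u$ is a subsolution of \eqref{eq:effective}, and it is a supersolution by the symmetric argument. Since \eqref{eq:effective} has only one Lipschitz solution, the whole family converges.
\end{proof}

\section{About correctors}\label{sec:correctors}

In this section the coefficients are almost surely $\Gamma$-periodic. We fix $p$ and write $h(t):=\HV(p+te)$. Choose $K$ so that the functions $t\,x\cdot e+v_\delta^{p+te}(x,\omega)$ are $K$-Lipschitz for all $|t|\le1$ and $\delta>0$. All $K$-Lipschitz $\Gamma$-periodic functions belong to one class $\LL(K,B)$. By an \emph{entire solution} we mean such a function $w$ for which $F_p[w]=\lambda$ in $\R^d$, for some constant $\lambda$.

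\begin{lemma}\label{lem:level}
Let $\omega\in\hat\Omega$. If an entire solution has slope $s$, then its level is $\lambda=h(s)$.
\end{lemma}

\begin{proof}
The function $\tilde w:=w-s\,x\cdot e$ is sublinear and solves $F_{p+se}[\tilde w]=\lambda$. For $\vartheta\in(0,1)$, choose $C_\vartheta$ so that $\tilde w+\vartheta\langle x\rangle+C_\vartheta\ge0$. By \eqref{eq:lip}, adding $(\lambda+C\vartheta)/\delta$ to this function gives a supersolution of the discounted equation at $p+se$, with $C$ independent of $\vartheta$ and $\delta$. Comparing it with $v_\delta^{p+se}$ and letting $\delta\to0^+$, we get $h(s)\le\lambda+C\vartheta$. The bound $h(s)\ge\lambda-C\vartheta$ is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:correctors}]
Up to replacing $e$ by $-e$, we can assume that $h$ is not constant on any interval $(-\eta,0)$.

Let $\Theta$ be the set of $s\in\R$ with the following property: for every open interval containing $s$, almost every environment admits an entire solution with slope in that interval. This set is closed. Since it suffices to consider rational intervals, we can fix a generic, $\Gamma$-periodic $\omega\in\hat\Omega$ such that every point of $\Theta$ is a limit of slopes of entire solutions in the environment $\omega$.\smallskip

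\noindent\emph{Step 1: a measure for each $t\in[-1,1]$.} Let $u_n(x):=t\,x\cdot e+v_{1/n}^{p+te}(x,\omega)$. By \eqref{eq:convergence} and periodicity,
\begin{equation}\label{eq:flat}
\begin{aligned}
&F_p[u_n]=h(t)+o(1)&&\hbox{in the slab over $[-2n,2n]$},\\
&\hat u_n(y)-\hat u_n(0)=ty+o(n)&&\hbox{uniformly for $|y|\le2n$.}
\end{aligned}
\end{equation}
Let $\nu^t$ be given by Proposition \ref{prop:average} with $I_n=[0,n]$. It is carried by entire solutions at level $h(t)$, and their slope $S$ has mean $t$.

We claim that $S\in\Theta$ almost surely. If the law of $S$ charges an open interval, there is a compact set of positive $\nu^t$-measure made of pairs whose slope lies in that interval. Its projection on $\Omega$ has positive probability. The union of all translates of this projection is $\sigma$-compact and invariant, so it has probability 1. Every environment in it admits an entire solution with slope in the interval. Hence the support of the law of $S$ is contained in $\Theta$.\smallskip

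\noindent\emph{Step 2: a barrier.} We show that
\begin{equation}\label{eq:barrier}
s\in\Theta,\quad s<t,\quad h(s)\ne h(t)\qquad\Longrightarrow\qquad S>s\quad\hbox{$\nu^t$-almost surely.}
\end{equation}
Let $c$ be given by Lemma \ref{lem:V} for $\Delta:=|h(s)-h(t)|/2$. Pick an entire solution $w$ in the environment $\omega$ whose slope $s'$ satisfies $s-c<s'<t$ and $|h(s')-h(s)|<\Delta$. Its level is $h(s')$ by Lemma \ref{lem:level}.

If $h(s)<h(t)$, we apply Lemma \ref{lem:V}(i) to the subsolution $u_n$ and the supersolution $w$, with $y_0=0$ and $N=n$. If $h(s)>h(t)$, we apply Lemma \ref{lem:V}(ii) to the subsolution $w$ and the supersolution $u_n$, with $y_0=N=n$. In both cases the hypotheses hold for large $n$, by \eqref{eq:flat} and $s'<t$, and the conclusion is \eqref{eq:faster} on $[0,n]$ with $f=\hat w$. Therefore $S\ge s'+c>s$.\smallskip

\noindent\emph{Step 3: existence.} For $t\in[-1,1]$, let $m(t)$ be the largest element of $\Theta\cap(-\infty,t]$. It exists by Step 1. We have
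\[
h(m(t))=h(t).
\]
Indeed, otherwise \eqref{eq:barrier} would give $S>m(t)$, and hence $S>t$, $\nu^t$-almost surely. This is impossible because $S$ has mean $t$.

Let $\eta\in(0,1)$. Since $h$ is continuous and not constant on $(-\eta,0)$, there is $t$ in this interval with $h(t)\notin\{h(-\eta),h(0)\}$. Then $m(t)\ne m(-\eta)$, which forces $m(t)>-\eta$. Moreover $m(t)<0$ and $h(m(t))\ne h(0)$. By \eqref{eq:barrier}, $S>-\eta$ almost surely under $\nu^0$. As $\eta$ is arbitrary and $S$ has mean zero, $S=0$ almost surely. Thus $\nu^0$ is carried by correctors, and its first marginal is $\P$.\smallskip

\noindent\emph{Step 4: the nondegenerate case.} Let $w_1,w_2$ be two random correctors for the same environment, with jointly stationary increments. By elliptic regularity they are of class $C^2$. Their difference $w$ solves $\tr(AD^2w)+b\cdot Dw=0$ for some bounded vector field $b$. Set
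\[
M(y):=\max_{z\in E}w(ye+z).
\]
This function is sublinear and has stationary increments. By periodicity and the maximum principle, it is quasiconvex.

Suppose that $M(y_1)<M(y_2)$ with positive probability, for some $y_1<y_2$. On this event $M$ is nondecreasing on $[y_2,+\infty)$. Let $X_k$ be the increment of $M$ over $[y_1,y_2]+k(y_2-y_1)$. By Birkhoff's theorem, the averages of $\min\{X_k^+,1\}$ have a positive limit almost surely on $\{X_0>0\}$. So $M$ grows linearly on this event, which is a contradiction. The case $M(y_1)>M(y_2)$ is symmetric. Hence $M$ is almost surely constant. Then $w$ attains its maximum, and $w\equiv w(0)=0$ by the strong maximum principle. This proves uniqueness.

Finally, let $w_1,w_2$ be conditionally independent given the environment, each having joint law $\nu^0$ with it. The law of this triple is translation invariant, so $w_1=w_2$ almost surely. It follows that $\nu^0$ is carried by the graph of a measurable map $\omega'\mapsto w(\cdot,\omega')$. The invariance of $\nu^0$ means that this map has stationary increments.
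\end{proof}

\section{The nonhomogenization result}\label{sec:nonhom}

We return to the original probability space and assume that $\tau$ has rank $k\ge2$. Let $W$ be the orthogonal complement of $\Per(\tau)$, and let $\pi$ be the orthogonal projection on $W$. We identify $W$ with $\R^k$ through an orthonormal basis starting with $e_1,e_2$.

We use Lind's version of the Rokhlin lemma \cite{Li75}, which reads as follows. For a free measure preserving action of $\R^k$ on a Lebesgue space, a cube $Q$ and $\eta>0$, there is a base set whose translates by the elements of $Q$ are pairwise disjoint and fill a measurable set of measure larger than $1-\eta$. On this set, the measure is the product of a measure on the base and the Lebesgue measure on $Q$.

\begin{lemma}\label{lem:rokhlin}
For every cube $Q=[0,M]^k\subset W$ and $\eta>0$, there are an event $\Omega_Q$ with $\P(\Omega_Q)>1-\eta$ and a measurable map $\xi:\Omega_Q\to Q$, uniformly distributed given $\Omega_Q$, such that
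\[
\omega\in\Omega_Q,\quad\xi(\omega)+\pi x\in Q\qquad\Longrightarrow\qquad\tau_x\omega\in\Omega_Q,\quad\xi(\tau_x\omega)=\xi(\omega)+\pi x.
\]
\end{lemma}

\begin{proof}
The stabilizer of $\omega$ is a closed subgroup of $\R^d$ which depends measurably on $\omega$, see \cite{AM66}. It is constant along orbits, because $\R^d$ is abelian. By ergodicity it equals $\Per(\tau)$ on an invariant Borel set of probability 1, to which we restrict. The compact group $\spn\Per(\tau)/\Per(\tau)$ acts on this set, and the orbit space of a compact group action is standard Borel, see \cite[Chapter 2]{Zim84}. The induced action of $W$ on the orbit space is free and preserves the image of $\P$. We apply Lind's theorem to it, and let $\xi$ be the pullback to $\Omega$ of the $Q$-coordinate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonhom}]
Let $\beta\in(0,1]$ be such that $2\beta\le|G(\pm ae_i)|$ for $i=1,2$. Set $i(n):=1$ for odd $n$ and $i(n):=2$ for even $n$.\smallskip

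\noindent\emph{Step 1: the potential.} Starting from $R_0:=1$, define
\[
\ell_n:=2^n,\qquad L_n:=2^{n+1}(2\ell_n+R_{n-1}),\qquad t_n:=nL_n,\qquad R_n:=2nt_n.
\]
Apply Lemma \ref{lem:rokhlin} to a cube $Q_n$ whose side is a multiple of $L_n$, and call $\xi_n$ the resulting map. If the side is large and $\eta$ is small, the event
\[
\mathcal A_n:=\{\omega\in\Omega_{Q_n}:\ \dist(\xi_n(\omega),\partial Q_n)\ge R_n+\ell_n\}
\]
has probability at least $1-2^{-n}$.

Let $\zeta_n:\R\to[0,1]$ be the $2^{-n}$-Lipschitz function which equals 1 within distance $\ell_n$ of $L_n\Z$ and vanishes at distance $2\ell_n$ or more from it. Define
\[
\chi_n(\omega):=\min\big\{\zeta_n(\xi_n(\omega)\cdot e_{i(n)}),\ 2^{-n}\dist(\xi_n(\omega),\partial Q_n)\big\}\qquad\hbox{on $\Omega_{Q_n}$,}
\]
and $\chi_n:=0$ elsewhere. For every $\omega$, the function $x\mapsto\chi_n(\tau_x\omega)$ is $2^{-n}$-Lipschitz. Indeed, it is enough to check that $\chi_n(\omega)-\chi_n(\tau_x\omega)\le2^{-n}|x|$ for $\omega\in\Omega_{Q_n}$. If $\xi_n(\omega)+\pi x\in Q_n$, this follows from Lemma \ref{lem:rokhlin}. Otherwise $\dist(\xi_n(\omega),\partial Q_n)\le|x|$, and so $\chi_n(\omega)\le2^{-n}|x|$.

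Set $V_0:=0$ and
\[
V_n(x,\omega):=\big(1-\chi_n(\tau_x\omega)\big)V_{n-1}(x,\omega)+(-1)^{n+1}\beta\,\chi_n(\tau_x\omega),\qquad V:=\limsup_{n\to+\infty}V_n.
\]
These fields are stationary and bounded by $\beta$. The $n$-th step increases the Lipschitz constant by at most $2^{1-n}\beta$, so $V$ is $2\beta$-Lipschitz.

Let $\mathcal B_n$ be the part of $\mathcal A_n$ where $\xi_n\cdot e_{i(n)}$ lies within distance $2\ell_n+R_{n-1}$ of $L_n\Z$. Then $\P(\mathcal B_n)\le2^{-n}$ by the choice of $L_n$. On $\mathcal A_n\setminus\mathcal B_n$ we have $V_n=V_{n-1}$ in the ball $B_{R_{n-1}}$. The radii $R_n$ are increasing. By the Borel-Cantelli lemma, almost surely and for all large $n$, we have $\omega\in\mathcal A_n$ and $V=V_n$ in $B_{R_n}$. In particular,
\begin{equation}\label{eq:walls}
V(x,\omega)=(-1)^{n+1}\beta\qquad\hbox{if $|x|<R_n$ and $\dist\big((\xi_n(\omega)+x)\cdot e_{i(n)},L_n\Z\big)\le\ell_n$.}
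\end{equation}

\noindent\emph{Step 2: barriers.} Choose a smooth $2L_n$-periodic function $w_n:\R\to\R$ such that
\[
|w_n|\le aL_n,\qquad|w_n'|\le a,\qquad|w_n''|\le2a/\ell_n,
\]
and $|w_n'|=a$ at distance $\ell_n$ or more from $L_n\Z$. A sawtooth with corners on $L_n\Z$, suitably smoothed, will do. Fix $\omega$ and $n$ for which \eqref{eq:walls} holds. Let $u$ solve \eqref{eq:HJ} with $\eps=1$, $H=G+V$ and zero initial datum. By comparison, $|u(t,x)|\le\beta t$.

Suppose that $n$ is odd, and let $w(x):=w_n((\xi_n(\omega)+x)\cdot e_1)$. We claim that
\[
G(Dw)+V\ge\beta\qquad\hbox{in $B_{R_n}$.}
\]
Where $|Dw|<a$, we have $V=\beta$ by \eqref{eq:walls}, and $G(Dw)\ge0$. Elsewhere $G(Dw)\ge2\beta$ and $V\ge-\beta$. This proves the claim. By \eqref{eq:lip} there is $C$, independent of $n$, such that
\[
\psi(t,x):=w(x)-aL_n-\frac{\langle x\rangle}n+\Big(\beta-\frac Cn\Big)t
\]
is a classical subsolution in $(0,t_n]\times B_{R_n}$. We have $\psi\le0$ at $t=0$. For $|x|=R_n$ and $t\le t_n$ we have $\psi\le-2t_n+\beta t\le-\beta t\le u$. Therefore $\psi(t_n,0)\le u(t_n,0)$, which gives
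\[
\beta\ge\frac{u(t_n,0)}{t_n}\ge\beta-\frac{C+2a+1}n.
\]

If $n$ is even, we use $e_2$ in place of $e_1$, and the same reasoning gives $G(Dw)+V\le-\beta$ in $B_{R_n}$. The function $w+aL_n+\langle x\rangle/n-(\beta-C/n)t$ is then a supersolution, and
\[
-\beta\le\frac{u(t_n,0)}{t_n}\le-\beta+\frac{C+2a+1}n.
\]
Since $u^\eps(1,0,\omega)=\eps\,u(1/\eps,0)$, the assertion holds with $\eps_n:=1/t_n$.
\end{proof}

\end{document}
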